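\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,enumitem,geometry,hyperref}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\Haus}{\mathscr H}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\BD}{\mathrm{BD}}
\newcommand{\BVA}{\mathrm{BV}^{\mathbb A}_{\mathrm{loc}}}
\newcommand{\Lb}{\mathrm L}
\newcommand{\TT}{\mathrm T}
\newcommand{\ty}{\mathrm t}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
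\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dfc}{def}

\begin{document}
\title[Critical expansions outside lower dimensional sets]{Critical $\Lb^p$--expansions of $\BV^{\A}$--maps\\ outside lower dimensional sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\textsc{Rai\c t\u a} characterized the operators $\A$ of order $k$ on $\R^n$ for which maps of bounded $\A$--variation have critical $\Lb^p$--Taylor expansions Lebesgue almost everywhere. We obtain such expansions outside $\Haus^{n-\ell}$--null sets. They follow from the endpoint trace inequality
\[
\int|D^{k-\ell}u|\dd\mu\le C\,\sup_{x,r}\frac{\mu(B_r(x))}{r^{n-\ell}}\,\|\A u\|_{\Lb^1},
\]
which we prove for odd $\ell$ and elliptic operators whose $(n-\ell)$--dimensional wave cone is trivial, and for all $\ell$ if $\A$ is $\C$--elliptic.

For first order operators, $\C$--ellipticity turns out to be equivalent both to this inequality and to the Federer--Vol'pert property $\Haus^{n-1}(S_u\setminus J_u)=0$. In particular, both hold in $\BD$, where the size of $S_u\setminus J_u$ was a long--standing open problem. In the plane we obtain a characterization for operators of every order. For even $\ell$, an example shows that the natural necessary conditions do not imply the inequality.
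\end{abstract}
\maketitle

\section{Introduction}
\subsection{First order operators}
Let $n\ge2$ and let $\A=\sum_{|\alpha|=k}A_\alpha\partial^\alpha$ be a constant coefficient operator on $\R^n$ between finite dimensional Euclidean spaces $V$ and $W$, with symbol $\A[\xi]=\sum A_\alpha\xi^\alpha$. It is \emph{elliptic} if $\A[\xi]$ is injective for all real $\xi\ne0$, and \emph{$\C$--elliptic} if this holds for all complex $\xi\neq0$. It is \emph{canceling} \cite{VS} if the spaces $\im\A[\xi]$, $\xi\in\R^n\setminus\{0\}$, have trivial intersection. We write $\BVA$ for the space of $u\in\Lb^1_{\rm loc}(\R^n,V)$ such that $\A u$ is a Radon measure. The symmetric gradient is $\C$--elliptic and gives the space $\BD$.

For $k=1$, \textsc{Rai\c t\u a} \cite{R} showed that ellipticity and cancellation together are equivalent to $\Lb^{n/(n-1)}$--differentiability $\mathscr L^n$--a.e.\ of all maps in $\BVA$. A $\BV$--map is controlled at many more points. Let $S_u$ be the set of non--Lebesgue points of $u$ and $J_u$ its approximate jump set. The Federer--Vol'pert Theorem \cite[Thm.~3.78]{AFP} gives $\Haus^{n-1}(S_u\setminus J_u)=0$. Its quantitative counterpart is the inequality $\int|u|\dd\mu\lesssim\|\mu\|_{n-1}\|Du\|_{\Lb^1}$ of \textsc{Meyers} and \textsc{Ziemer} \cite{MZ}. Here, for a positive measure $\mu$,
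\[
\|\mu\|_a:=\sup_{x\in\R^n,\ r>0}r^{-a}\mu(B_r(x)).
\]
Both results rest on the coarea formula, and both have remained open for $\BD$. \textsc{Kohn} \cite{Kohn} proved that $S_u\setminus J_u$ has zero Riesz capacity, hence dimension at most $n-1$. \textsc{Ambrosio}, \textsc{Coscia} and \textsc{Dal Maso} \cite{ACDM} proved that the symmetric gradient does not charge this set. The capacitary bound was extended to $\C$--elliptic operators in \cite{DG,AS}. \textsc{Arroyo-Rabasa} and \textsc{Skorobogatova} \cite{AS} also showed that $S_u\setminus J_u$ is purely unrectifiable, and they record the conjectures that it is $\Haus^{n-1}$--$\sigma$--finite and $|\A u|$--null. \textsc{Gmeineder}, \textsc{Rai\c t\u a} and \textsc{Van Schaftingen} \cite{GRVS} proved trace inequalities for measures of dimension greater than $n-1$. In dimension $n-1$ they treated hyperplanes, and noted that the case of general measures was known only for $\A=D^k$. One cannot reduce to $\BV$ by approximation, as $\BV$ is not norm dense in $\BD$ \cite{LN}.

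\begin{theorem}\label{thm:first}
If $k=1$, the following are equivalent:
\begin{enumerate}
\item $\A$ is $\C$--elliptic.
\item $\int|u|\dd\mu\lesssim\|\mu\|_{n-1}\|\A u\|_{\Lb^1}$ for all $u\in\mathrm C^\infty_c(\R^n,V)$ and all positive measures $\mu$.
\item $\Haus^{n-1}(S_u\setminus J_u)=0$ for all $u\in\BVA$.
\item For all $u\in\BVA$ we have $\limsup_{r\downarrow0}\fint_{B_r(x)}|u|<\infty$ for $\Haus^{n-1}$--a.e.\ $x$.
\end{enumerate}
\end{theorem}
Since $|\A u|\ll\Haus^{n-1}$ for $\C$--elliptic operators \cite{AR}, this settles both conjectures.

\subsection{A new trace inequality}
For $1\le\ell\le\min\{k,n\}$, consider the estimate
\begin{equation}\tag{$\TT_\ell$}\label{eq:T}
\int|D^{k-\ell}u|\dd\mu\lesssim\|\mu\|_{n-\ell}\,\|\A u\|_{\Lb^1}\qquad\text{for all }u\in\mathrm C^\infty_c(\R^n,V),\ \mu\ge0.
\end{equation}
For $\ell=n$ this is the bound $\|D^{k-n}u\|_{\Lb^\infty}\lesssim\|\A u\|_{\Lb^1}$. It was proved for elliptic canceling operators in \cite{BVS}. By \cite[Thm.~1.3]{R}, an elliptic operator satisfies it exactly when it is \emph{weakly canceling}, that is,
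\[
\int_{\mathbb S^{n-1}}\A[\xi]^{-1}w\otimes\xi^{\otimes(k-n)}\dd\Haus^{n-1}(\xi)=0\qquad\text{for all }w\in\bigcap_{\xi\ne0}\im\A[\xi].
\]
This is automatic for odd $n$. We extend the result to codimensions $\ell<n$.

Let $1\le d\le n-1$. Following \cite{AR}, we call $\A$ \emph{$d$--vanishing} if for every $w\in W\setminus\{0\}$ there is a $d$--dimensional subspace $H\subset\R^n$ such that
\[
w\notin\im\A[\xi]\qquad\text{for all }\xi\in H\setminus\{0\}.
\]
Equivalently, the $d$--dimensional wave cone of \cite{ADHR} is trivial. The condition gets stronger as $d$ grows, and for $d=1$ it is cancellation. Every $\C$--elliptic operator is $(n-1)$--vanishing (Lemma~\ref{lem:Cell}). So are some others, such as $D\Delta$.

\begin{theorem}\label{thm:trace}
Let $\A$ be elliptic and $d$--vanishing, and let $\ell\le\min\{k,n\}$. Suppose that either $\ell>n-d$, or $\ell=n-d$ is odd. Then \eqref{eq:T} holds. In particular, $\C$--elliptic operators satisfy \eqref{eq:T} for all $1\le\ell\le\min\{k,n\}$.
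\end{theorem}

Inequalities of this type were obtained for divergence--free measures, below the endpoint, in \cite{RSS}, and in a martingale model in \cite{Sto2}. The general problem is discussed in \cite{SS}.

The proof has two parts. First, if the polar of $\A u$ is almost constant on a ball, then most of $|\A u|$ has square integrable projections onto an open set of $d$--planes. The work of \textsc{Chang} and \textsc{Tolsa} \cite{CT}, related to that of \textsc{Martikainen} and \textsc{Orponen} \cite{MO}, then controls odd singular integrals on that part. Second, we fix $\mu$ and take an extremizer for \eqref{eq:T}. If the best constant is very large, comparison with local mollifications forces the polar of the extremizer to be almost constant on most balls at each scale. A stopping time argument then bounds the best constant.

Several ingredients are borrowed. The use of ellipticity in the direction of an almost constant polar comes from \cite{DR}, its combination with projections from \cite{ADHR}, and $\Lb^p$--bounds by absorption from \cite{ADHRS}. The loss of mass under averaging was used to detect almost constant polars in \cite{ASW,Sto}. The stopping time step is modelled on \cite{Ler}. A different quantitative form of \cite{ADHR}, for first order constraints, was recently given in \cite{DGPR}.

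\subsection{Higher order operators}
The main differentiability theorem of \cite[Thm.~1.4]{R} states that, for $1\le j\le\min\{k,n\}$, the map $D^{k-j}u$ has an $\Lb^{n/(n-j)}$--Taylor expansion of order $j$ at $\mathscr L^n$--a.e.\ point, provided that $\A$ is elliptic and canceling (weakly canceling if $j=n$). This extends the first part of a theorem of \textsc{Dorronsoro} on $\BV^k$ \cite[Thm.~1]{Dor}. The other parts concern lower dimensional exceptional sets, and their extension was left open in \cite{R}. To state it, put
\[
\Theta_\ell:=\Big\{x\colon\limsup_{r\downarrow0}r^{\ell-n}|\A u|(B_r(x))>0\Big\}.
\]
The Calder\'on--Zygmund classes $\ty$ and $\TT$ are recalled in Section~\ref{sec:spaces}.

\begin{theorem}\label{thm:diff}
Let $\A$ be elliptic and $d$--vanishing, $u\in\BVA$, $\ell\le j\le\min\{k,n\}$, and $p=n/(n-j)$.
\begin{enumerate}
\item If $\ell>n-d$, then $D^{k-j}u\in\ty^{j-\ell,(p,1)}(x)$ for $\Haus^{n-\ell}$--a.e.\ $x\in\R^n$.
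\item If $\ell=n-d$ is odd, the same holds for $\Haus^{n-\ell}$--a.e.\ $x\notin\Theta_\ell$. The set $\Theta_\ell$ is countably $\Haus^{n-\ell}$--rectifiable, and $D^{k-j}u\in\TT^{j-\ell,(p,1)}(x)$ at $\Haus^{n-\ell}$--a.e.\ point of it.
\end{enumerate}
\end{theorem}
For $\C$--elliptic operators this covers every $\ell\ge1$. The case $\ell=k=n$ is the continuity theorem of \cite{RSk}. For a converse, let $\A_H$ denote the operator on a subspace $H$ whose symbol is the restriction of $\A[\cdot]$ to $H$.

\begin{theorem}\label{thm:nec}
Let $1\le\ell\le j\le k$ and $\ell<n$. Suppose that every $u\in\BVA$ satisfies $D^{k-j}u\in\TT^{j-\ell,1}(x)$ for $\Haus^{n-\ell}$--a.e.\ $x$. Then $\A$ is elliptic, $\A_H$ is canceling whenever $\dim H=\ell+1$, and $\A_H$ is weakly canceling whenever $\dim H=\ell$.
\end{theorem}

\begin{corollary}\label{cor:curves}
Let $n$ be even and $\ell=n-1\le j\le\min\{k,n\}$. The following are equivalent:
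\begin{enumerate}
\item $\A$ is elliptic and canceling.
\item $\A$ is elliptic and satisfies \eqref{eq:T}.
\item Every $u\in\BVA$ satisfies $D^{k-j}u\in\TT^{j-\ell,(n/(n-j),1)}(x)$ for $\Haus^1$--a.e.\ $x$.
\end{enumerate}
\end{corollary}

Thus the characterization is complete for first order operators in all dimensions and, together with \cite{R}, for all orders in the plane. We do not obtain a characterization for all $n$, $k$ and $\ell$. One might hope that the conditions of Theorem~\ref{thm:nec} always imply \eqref{eq:T}. For $\ell=2$ this is false (Example~\ref{ex:nonuniform}). For odd $\ell<n-1$ and $k\ge2$ we leave the question open. It is closely tied to the unsolved problem of computing the least dimension of the measures $\A u$, see \cite{SS}.

\medskip
Section~\ref{sec:prel} collects preliminaries and Section~\ref{sec:trace} contains the proof of Theorem~\ref{thm:trace}. Consequences and examples follow in Section~\ref{sec:cons}. Theorems~\ref{thm:diff} and~\ref{thm:nec} are proved in Section~\ref{sec:diff}, and Theorem~\ref{thm:first} in Section~\ref{sec:first}.

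\section{Preliminaries}\label{sec:prel}
Constants depend only on $\A$, unless a subscript indicates otherwise. Balls are open, $B_r:=B_r(0)$, and cubes are half--open with sides parallel to the axes. Concentric dilates are written $\lambda B$ and $\lambda Q$. A \emph{$d$--plane} is a $d$--dimensional subspace $H$, and $\pi_H$ is the orthogonal projection onto it. For a vector measure $G$ we write $\|G\|:=|G|(\R^n)$ and $\vec G:=\mathrm dG/\mathrm d|G|$. The centred Hardy--Littlewood maximal operator is $M$. We fix a radial mollifier $\rho\ge0$, supported in $B_1$ and positive on $\overline{B_{1/2}}$. Subscripts on mollifiers denote $\Lb^1$--dilations. Summation over dyadic annuli gives
\begin{equation}\label{eq:annuli}
\int\min\{1,(r/|x-z|)^{\gamma}\}\dd\mu(x)\lesssim_{\gamma,a}\|\mu\|_a\,r^a\qquad\text{if }\gamma>a\ge0.
\end{equation}

\subsection{Function spaces}\label{sec:spaces}
Following \cite{CZ,R}, we write $f\in\TT^{s,(p,q)}(x)$ if there is a polynomial $P$ of degree at most $s$ such that
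\[
\|f-P\|_{\Lb^{p,q}(B_r(x))}=O(r^{s+n/p})\qquad\text{as }r\downarrow0.
\]
We write $f\in\ty^{s,(p,q)}(x)$ if $O$ can be replaced by $o$. Here $\Lb^{p,q}$ is the Lorentz space, $\Lb^{\infty,1}:=\Lb^\infty$, and $\TT^{s,1}:=\TT^{s,(1,1)}$.

\subsection{Elliptic operators}
Let $\A$ be elliptic. Define homogeneous operators by their symbols:
\[
L:=\det(\A^*\A),\qquad\B:=\operatorname{adj}(\A^*\A)\A^*,\qquad\cA:=L\,\mathrm{Id}_W-\A\B .
\]
Then $L$ is scalar and elliptic, of even order $m$. We have $\B\A=L$ and $\cA\A=0$. For $\xi\ne0$, the matrix $\cA[\xi]$ is symmetric with kernel $\im\A[\xi]$.

By \cite[Thm.~7.1.20]{Hor}, $L$ has a fundamental solution $E=E_0-P\log|\cdot|$. Here $E_0$ is smooth away from $0$, $P$ is a polynomial (zero if $m<n$), and both are homogeneous of degree $m-n$. We may take $E$ even. For $1\le j\le k$, the kernel $K_j:=D^{k-j}\B E$ is locally integrable. If $j<n$, it is homogeneous of degree $j-n$ and has parity $(-1)^j$. If $j\ge n$, it is $O(|\log|x||)$ near $0$. For compactly supported distributions $v$,
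\begin{equation}\label{eq:rep}
D^{k-j}v=K_j\star\A v .
\end{equation}
Fix $\chi\in\mathrm C_c^\infty(B_{1/8})$ equal to $1$ near $0$, and put
\[
\Phi:=\delta_0-L(\chi E)\in\mathrm C^\infty_c(B_{1/8}),\qquad\widetilde K_j:=D^{k-j}\B(\chi E)\in\Lb^1 .
\]
Every distribution $v$ satisfies $D^{k-j}v=D^{k-j}\Phi\star v+\widetilde K_j\star\A v$. Hence $\BVA\subset\mathrm W^{k-1,1}_{\rm loc}$ and, by scaling,
\begin{equation}\label{eq:interior}
\sum_{j=1}^kr^{-j}\|D^{k-j}v\|_{\Lb^1(B_{2r})}\lesssim|\A v|(B_{3r})+r^{-k}\|v\|_{\Lb^1(B_{3r})}.
\end{equation}
The next fact is due to \textsc{Arroyo-Rabasa} \cite{AR}. We include a short proof.

\begin{lemma}\label{lem:Cell}
Every $\C$--elliptic operator is $(n-1)$--vanishing.
\end{lemma}
\begin{proof}
For $w\neq0$, the set $Y:=\{[\zeta]\in\C\mathbb P^{n-1}\colon w\in\im\A[\zeta]\}$ is algebraic. On the cone over $Y$, the solution $v(\zeta)\ne0$ of $\A[\zeta]v=w$ is $(-k)$--homogeneous, and regular by Cramer's rule. Suppose that $Y$ has an irreducible component of positive dimension, and let $\lambda$ be a linear form not vanishing identically on it. Then $\lambda^kv$ is regular on this component, hence constant. But $\lambda$ has a zero there, a contradiction. So $Y$ is finite, and some real hyperplane contains none of the corresponding lines.
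\end{proof}

\subsection{Singular integrals}
Let $1\le d\le n-1$ and let $K$ be odd, $(-d)$--homogeneous and smooth away from $0$. For a finite measure $G$, put
\[
K^\sharp G(x):=\sup_{\eps>0}\Big|\int_{|x-y|>\eps}K(x-y)\dd G(y)\Big|+\sup_{r>0}\frac{|G|(B_r(x))}{r^d}.
\]
This function is lower semicontinuous: in the first supremum it suffices to use those $\eps$ for which $|G|(\partial B_\eps(x))=0$. We use the following known result.

\begin{theorem}\label{thm:CT}
Let $H_0$ be a $d$--plane, $0<\beta<1$, and $\mathcal C:=\{z\colon|\pi_{H_0}z|<\beta|z|\}$. Let $\nu\ge0$ be compactly supported, with $\|\nu\|_d\le1$ and
\[
\int_{x+\mathcal C}|x-y|^{-d}\dd\nu(y)\le1\qquad\text{for $\nu$--a.e. }x.
\]
Then $\nu(\{K^\sharp G>t\})\le C_{K,\beta}\|G\|/t$ for every finite measure $G$ and every $t>0$.
\end{theorem}
Indeed, the truncated operators are uniformly bounded on $\Lb^2(\nu)$ by \cite[Thm.~10.2]{CT}; see also \cite[\S1.3]{Dab}. For a measure with $\|\nu\|_d\le1$, this implies the weak type bound for the maximal truncation \cite[Thm.~2.21]{Tol}. The second term of $K^\sharp$ is handled by Vitali's covering lemma.

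\section{Proof of Theorem~\ref{thm:trace}}\label{sec:trace}
Let $\A$ be elliptic and $d$--vanishing. Let $X$ be the space of finite $W$--valued measures $F$ with $\cA F=0$. It is weakly--$*$ closed. For $F\in X$ and a ball $B$, define the \emph{defect}
\begin{equation}\label{eq:def}
\dfc(B):=|F|(B)-|F(B)|=\frac12\min_{|w|=1}\int_B|\vec F-w|^2\dd|F|.
\end{equation}

\begin{lemma}\label{lem:proj}
There is $\alpha>0$ with the following property. For every $F\in X$ there are a compact set $\Sigma\subset\overline{B_1}$ and a $d$--plane $H_0$ such that
\[
|F|(B_1\setminus\Sigma)\lesssim\dfc(B_4),\qquad\|(\pi_H)_\#(|F|\res\Sigma)\|_{\Lb^2(H)}\lesssim|F|(B_4)
\]
for all $d$--planes $H$ with $\|\pi_H-\pi_{H_0}\|\le\alpha$.
\end{lemma}
It is essential that $\Sigma$ does not depend on $H$.

\begin{proof}
We may assume that $\sigma:=|F|\res B_4$ has mass one. Let $w$ attain the minimum in \eqref{eq:def} for $B_4$. Since $\A$ is $d$--vanishing and the unit sphere of $W$ is compact, there are $\alpha>0$, depending only on $\A$, and a $d$--plane $H_0$ such that
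\begin{equation}\label{eq:ellH}
|\cA[\xi]w|\ge\alpha|\xi|^m\qquad\text{for }\xi\in H,\quad\|\pi_H-\pi_{H_0}\|\le\alpha.
\end{equation}
We use parameters $\lambda\ge1$, $0<\eps\le1/(12\lambda)$ and $\delta>0$, which will be fixed in this order. Let
\[
\Sigma:=\Big\{x\in\overline{B_1}\colon\int_{B_R(x)}|\vec F-w|^2\dd\sigma\le\delta^2\sigma(B_R(x))\text{ for all }R>0\Big\}.
\]
This set is closed, since it suffices to test radii with $\sigma(\partial B_R(x))=0$. By Besicovitch's covering theorem, $\sigma(B_1\setminus\Sigma)\lesssim\delta^{-2}\dfc(B_4)$. To prove the second estimate, assume that $\Sigma\ne\emptyset$, fix $H$ as in \eqref{eq:ellH}, and write $\pi:=\pi_H$. Functions on $H$ are extended to $\R^n$ by composition with $\pi$.

\emph{Step 1: mollification at a variable scale.} For $0<\tau<1$ let $\Delta:=\tau+\dist(\cdot,\Sigma)$. A regularized distance \cite[Ch.~VI, \S2]{Stein} provides a smooth function $r$ on $\R^n$ with
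\[
c\eps\Delta\le r\le\eps\Delta,\qquad|D^ir|\lesssim\eps\Delta^{1-i}\le\eps r^{1-i}\quad(1\le i\le m).
\]
(Regularize the distance to $\Sigma\times\{0\}$ in $\R^{n+1}$ and restrict it to height $\tau$.) No constant below depends on $\tau$.

Let $\phi,\Gamma$ be smooth functions of integral one supported in the unit ball of $H$. We take $\phi\ge0$, and $\Gamma$ with vanishing moments of orders $1,\dots,m$. Put $\Psi:=\phi+\Gamma_\lambda-\Gamma_\lambda\star\phi$. Since $\delta_0-\Psi=(\delta_0-\phi)\star(\delta_0-\Gamma_\lambda)$, convolution with $\Psi$ reproduces polynomials of degree at most $m$. Moreover, $|\Psi-\phi|\lesssim\lambda^{-d-1}\mathbf 1_{B_{2\lambda}}$. For $h$ defined on $H$ and $y\in\R^n$, set
\begin{gather*}
S_0h(y):=(\phi_{r(y)}\star h)(\pi y),\qquad Sh(y):=(\Psi_{r(y)}\star h)(\pi y),\\
h^*(y):=\sup_{R\ge r(y)}\fint_{H\cap B_R(\pi y)}|h|.
\end{gather*}
With $M$ the maximal operator on $H$, we have
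\begin{equation}\label{eq:S}
|S_0h|\lesssim h^*,\qquad|Sh-S_0h|\lesssim\lambda^{-1}h^*,\qquad h^*\lesssim S_0(Mh).
\end{equation}
Let $\mathcal N$ be the norm of the functional $g\mapsto\int S_0g\dd\sigma$ on $\Lb^2(H)$. It is finite because $r\ge c\eps\tau$. By \eqref{eq:S} and the maximal theorem,
\begin{equation}\label{eq:N}
\int h^*\dd\sigma\lesssim\mathcal N\|h\|_{\Lb^2(H)}.
\end{equation}

\emph{Step 2: a commutator estimate.} For smooth $\psi$ on $H$ and $h:=|D^m\psi|$, we claim that
\begin{equation}\label{eq:comm}
|D^m(S\psi)-S(D^m\psi)|\le C_\lambda\eps\,h^*.
\end{equation}
Write $S\psi(y)=U(y,r(y))$, where $U(x,t):=(\Psi_t\star\psi)(\pi x)$. By the chain rule, the difference in \eqref{eq:comm} is a sum of terms
\[
D_x^a\partial_t^bU\cdot D^{c_1}r\cdots D^{c_b}r,\qquad b\ge1,\quad c_i\ge1,\quad a+c_1+\dots+c_b=m.
\]
Since $b\ge1$, subtracting a polynomial of degree less than $m$ from $\psi$ does not change these terms. Poincar\'e's inequality on $H\cap B_{2\lambda r}(\pi y)$ therefore bounds the first factor by $C_\lambda r^{m-a-b}h^*$. The remaining product is at most $C\eps^br^{a+b-m}$, and \eqref{eq:comm} follows.

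\emph{Step 3: averaging the polar.} We claim that
\begin{equation}\label{eq:carl}
\int|\vec F-w|\,h^*\dd\sigma\lesssim\delta\eps^{-d}\int h^*\dd\sigma .
\end{equation}
For $y\in B_4$, let $B^y$ be the ball of radius $2\Delta(y)$ centred at a point of $\Sigma$ nearest to $y$. Then $y\in\frac12B^y$, and $\int_{B^y}|\vec F-w|\dd\sigma\le\delta\sigma(B^y)$ by the Cauchy--Schwarz inequality. If $z\in B^y$, both $|z-y|$ and $r(z)$ are at most $3\Delta(y)\lesssim r(y)/\eps$. Hence $h^*(z)\ge c\eps^dh^*(y)$.

Morse's covering theorem \cite{Mor} extends that of Besicovitch to balls with $y\in\frac12B^y$. It gives a cover of $B_4\cap\{h^*>t\}$ by balls $B^y$ with $h^*(y)>t$ and bounded overlap. Thus
\[
\int_{\{h^*>t\}}|\vec F-w|\dd\sigma\lesssim\delta\,\sigma(\{h^*>c\eps^dt\}).
\]
Integration in $t$ gives \eqref{eq:carl}.

\emph{Step 4: testing the equation.} Let $g$ be a real Schwartz function on $H$ with $\|g\|_{\Lb^2}=1$ and $\hat g=0$ near the origin. Such functions are dense in the unit sphere of $\Lb^2(H)$. Define $\psi\colon H\to W$ by
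\[
\hat\psi(\xi):=(-1)^{m/2}\,|\cA[\xi]w|^{-2}\,\hat g(\xi)\,\cA[\xi]w.
\]
Then $w\cdot\cA\psi=g$. The function $h:=|D^m\psi|$ satisfies $|g|\lesssim h$ and, by \eqref{eq:ellH}, $\|h\|_{\Lb^2}\lesssim1$. After subtracting a polynomial of degree less than $m$, we also have $\|\psi\|_{\Lb^1(H\cap B_5)}\lesssim1$.

Take $\zeta\in\mathrm C^\infty_c(B_4)$ equal to $1$ on $B_3$. As $\cA$ is formally self--adjoint,
\[
\int\cA(\zeta S\psi)\cdot\vec F\dd\sigma=0.
\]
On $B_4\setminus B_2$ we have $c\eps\le r\le6\eps\le1/(2\lambda)$. So $S_0g$ and $\cA(\zeta S\psi)$ are bounded there by $C_{\lambda,\eps}$. On $B_2$, \eqref{eq:S} and \eqref{eq:comm} give
\[
|\cA(S\psi)\cdot\vec F-S_0g|\lesssim\big(\lambda^{-1}+C_\lambda\eps+|\vec F-w|\big)h^*.
\]
We integrate, use \eqref{eq:carl} and \eqref{eq:N}, and take the supremum over $g$. The result is
\[
\mathcal N\le C_{\lambda,\eps}+C\big(\lambda^{-1}+C_\lambda\eps+\delta\eps^{-d}\big)\mathcal N .
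\]
Choose $\lambda$, $\eps$, $\delta$ so that the last coefficient is at most $1/2$. Then $\mathcal N\lesssim1$. Finally, $r\le\tau$ on $\Sigma$. For $0\le g\in\mathrm C_c(H)$ we obtain
\[
\int_\Sigma g(\pi y)\dd\sigma(y)=\lim_{\tau\downarrow0}\int_\Sigma S_0g\dd\sigma\lesssim\|g\|_{\Lb^2(H)}.\qedhere
\]
\end{proof}

Until the end of the proof of Proposition~\ref{prop:main}, $\ell=n-d\le k$ is odd and $K:=K_\ell$. This kernel is odd and $(-d)$--homogeneous.

\begin{lemma}\label{lem:weak}
Let $F\in X$, let $B$ be a ball of radius $R$, and let $G$ be a finite $W$--valued measure. Then, for all $t>0$,
\[
|F|(B\cap\{K^\sharp G>t\})\lesssim\dfc(4B)+|F|(4B)\Big(\frac{\|G\|}{tR^d}\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
By scaling, let $B=B_1$ and $|F|(B_4)=1$. Take $\Sigma$ and $H_0$ from Lemma~\ref{lem:proj} and put $\nu_0:=|F|\res\Sigma$. We first pass from projections to cones, as in \cite{MO,CT}.

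Write $z=z'+z''\in H_0\oplus H_0^\perp$. For a linear map $A\colon H_0^\perp\to H_0$ of Hilbert--Schmidt norm less than $a$, let $\pi_Az:=z'-Az''$. If $a=a(\alpha)$ is small, $\pi_A$ is one of the projections $\pi_H$ of Lemma~\ref{lem:proj} followed by a $2$--bi--Lipschitz linear map. Therefore
\[
(\nu_0\otimes\nu_0)(\{(x,y)\colon|\pi_A(x-y)|\le s\})\lesssim s^d\qquad\text{for all }s>0.
\]
If $z$ lies in $\mathcal C:=\{|z'|<a|z|/4\}$ and $s$ is small, the set of such $A$ with $|\pi_Az|\le s$ has Lebesgue measure at least $c(s/|z|)^d$. Integration in $A$ and Fatou's Lemma give
\[
\iint_{y-x\in\mathcal C}|x-y|^{-d}\dd\nu_0(y)\dd\nu_0(x)\lesssim1.
\]
Next, if $f$ is the density of $(\pi_{H_0})_\#\nu_0$, then $s^{-d}\nu_0(B_s(x))\lesssim Mf(\pi_{H_0}x)$, and $\int fMf\lesssim1$. So the function
\[
U(x):=\sup_{s>0}s^{-d}\nu_0(B_s(x))+\int_{x+\mathcal C}|x-y|^{-d}\dd\nu_0(y)
\]
satisfies $\int U\dd\nu_0\lesssim1$. For $b>0$, Theorem~\ref{thm:CT} applies to $2^{-d}b^{-1}\nu_0\res\{U\le b\}$. Hence
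\[
\nu_0(\{K^\sharp G>t\})\lesssim b^{-1}+b\|G\|/t.
\]
Optimize in $b$ and add the bound for $|F|(B_1\setminus\Sigma)$.
\end{proof}

\begin{proposition}\label{prop:main}
Let $\mu\ge0$ have a bounded, compactly supported density, and let $\|\mu\|_d\le1$. Then $\int|K\star F|\dd\mu\le C\|F\|$ for all $F\in X$, where $C$ depends only on $\A$.
\end{proposition}
\begin{proof}
Let $\Lambda$ be the best constant for this $\mu$. There are kernels $K^i\in\mathrm C_0(\R^n)$ with $\sup_y\int|K-K^i|(x-y)\dd\mu(x)\to0$. So $\Lambda<\infty$, and $F\mapsto\int|K\star F|\dd\mu$ is weakly--$*$ sequentially continuous on the unit ball of $X$. Assuming $\Lambda>0$, we may thus fix $F\in X\setminus\{0\}$ with
\begin{equation}\label{eq:extr}
\int|K\star F|\dd\mu=\Lambda\|F\|.
\end{equation}
Let $N(R)$ be the least constant such that
\[
\int_Q|K\star(F\res3Q)|\dd\mu\le N(R)\,|F|(3Q)
\]
for all cubes $Q$ of side at most $R$. Since $\mu$ has bounded density, $N(R)$ is finite and tends to $0$ as $R\downarrow0$. Split $Q$ into $2^n$ equal cubes $Q'$. On each of them, $|K\star(F\res(3Q\setminus3Q'))|\lesssim\operatorname{side}(Q)^{-d}|F|(3Q)$. As $\|\mu\|_d\le1$, it follows that
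\begin{equation}\label{eq:double}
N(2R)\le2^nN(R)+C_0 .
\end{equation}

Fix $R$ and a cube $Q$ of side at most $R$ with $|F|(3Q)>0$. Write $N:=N(R)$. The dilations $F\mapsto F(\theta\,\cdot)$, $\mu\mapsto\theta^{-d}\mu(\theta\,\cdot)$ preserve $\Lambda$, $\|\mu\|_d$ and \eqref{eq:extr}. So we may assume that $Q$ has side $1$, and also that $|F|(3Q)=1$.

\emph{Step 1: the extremizer has small defect.} Let $0<s<1/8$, and let $\eta$ be a cut--off function supported in the interior of $2Q$, with $0\le\eta\le1$ and $\eta=1$ on $\frac74Q$. Define
\[
v:=(\delta_0-\rho_s)\star\B(\chi E)\star F,\qquad G:=\A(\eta v).
\]
Since $\A\B F=LF$, we have
\[
\A v=(\delta_0-\rho_s)\star(F-\Phi\star F),\qquad D^{k-j}v=(\widetilde K_j-\rho_s\star\widetilde K_j)\star F\quad(1\le j\le k).
\]
On $2Q$ these expressions depend only on $F\res3Q$. By the Leibniz rule, $G\in X$ and $\|G-\eta(F-\rho_s\star F)\|\lesssim\omega(s)$, where
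\[
\omega(s):=s+\|\Phi-\rho_s\star\Phi\|_{\Lb^1}+\sum_{j=1}^k\|\widetilde K_j-\rho_s\star\widetilde K_j\|_{\Lb^1}\longrightarrow0\qquad\text{as }s\downarrow0.
\]
Consequently,
\begin{equation}\label{eq:compet}
\|F-G\|\le\|F\|-\int\eta\dd|F|+\int\eta\,|\rho_s\star F|\dd x+C\omega(s).
\end{equation}
By \eqref{eq:rep}, $K\star G=D^{k-\ell}(\eta v)$, so
\[
\int|K\star G|\dd\mu\lesssim\sum_{j=\ell}^k\int_{2Q}\big(|\widetilde K_j\star F|+|\rho_s\star\widetilde K_j\star F|\big)\dd\mu .
\]
The mollified terms contribute at most $Cs^{-n}$. For $j>\ell$ we have $|\widetilde K_j(x)|\lesssim|x|^{1/2-d}$, so these terms contribute at most $C$. For $j=\ell$, split $2Q$ into cubes $Q'$ of side $1/4$. On each of them, $\widetilde K_\ell\star F=K\star(F\res3Q')+O(1)$. Altogether,
\[
\int|K\star G|\dd\mu\lesssim N+s^{-n}.
\]

By \eqref{eq:extr} and the definition of $\Lambda$, we have $\Lambda\|F\|\le\Lambda\|F-G\|+\int|K\star G|\dd\mu$. Combine this with \eqref{eq:compet} and with $\int\eta\,(\rho_s\star|F|)\dd x\le\int\eta\dd|F|+Cs$. We obtain
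\[
\int\eta\,\big(\rho_s\star|F|-|\rho_s\star F|\big)\dd x\lesssim\omega(s)+\Lambda^{-1}(N+s^{-n}).
\]
The expression in brackets equals $\frac12\min_{|w|=1}\int\rho_s(x-y)|\vec F(y)-w|^2\dd|F|(y)$. It is thus at least $cs^{-n}\dfc(B)$ for every ball $B\subset B_{s/2}(x)$.

Cover $\frac32Q$ by balls $B^i$ of radius $s/12$, centred in $\frac32Q$, such that the $4B^i$ have bounded overlap. For $x\in B^i$ we have $\eta(x)=1$ and $4B^i\subset B_{s/2}(x)$. Hence
\begin{equation}\label{eq:smalldef}
\sum_i\dfc(4B^i)\lesssim\omega(s)+\Lambda^{-1}(N+s^{-n}).
\end{equation}

\emph{Step 2: stopping cubes.} Let $F_0:=F\res3Q$ and $O:=\{K^\sharp F_0>t\}$, a bounded open set. By Lemma~\ref{lem:weak} and \eqref{eq:smalldef},
\begin{equation}\label{eq:O}
|F|(O\cap\tfrac32Q)\lesssim\omega(s)+\Lambda^{-1}(N+s^{-n})+(ts^d)^{-1/2}.
\end{equation}
Take a Whitney decomposition of $O$ into cubes $Q'$ with $\dist(Q',\R^n\setminus O)\lesssim\operatorname{side}(Q')$, such that the $3Q'$ lie in $O$ and have bounded overlap. Since $K^\sharp F_0\lesssim|\cdot|^{-d}\star|F_0|$, we have $\mathscr L^n(O)\lesssim t^{-n/d}$. So if $t$ exceeds a fixed constant, all $Q'$ have side at most $1/8$. Those meeting $Q$ then satisfy $3Q'\subset\frac32Q$.

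Let $Q'$ be such a cube and $x\in Q'$. Choose $z\notin O$ and $\eps\lesssim\operatorname{side}(Q')$ with $3Q'\subset B_{\eps/2}(z)$. Then
\begin{align*}
|K\star(F_0-F\res3Q')(x)|&\lesssim\Big|\int_{|y-z|>\eps}K(z-y)\dd F_0(y)\Big|\\
&\quad+\int_{|y-z|>\eps}\frac{\eps\dd|F_0|(y)}{|y-z|^{d+1}}+\frac{|F_0|(B_{2\eps}(z))}{\eps^d}\lesssim K^\sharp F_0(z)\le t.
\end{align*}
Outside $O$ we have $|K\star F_0|\le t$ almost everywhere. Since $\mu(Q)\lesssim1$,
\[
\int_Q|K\star F_0|\dd\mu\le Ct+N\sum_{Q'\cap Q\ne\emptyset}|F|(3Q')\le Ct+CN|F|(O\cap\tfrac32Q).
\]

\emph{Step 3: conclusion.} Insert \eqref{eq:O}. Fix $s$ small and then $t$ large, both depending only on $\A$. Taking the supremum over $Q$, we find
\[
N(R)\le C_1+\tfrac14N(R)+C_2\Lambda^{-1}N(R)\big(N(R)+1\big)\qquad\text{for all }R>0.
\]
Let $C_3:=2^{n+1}C_1+C_0$, and suppose that $\Lambda\ge4C_2(C_3+1)$. If $N(R)\le C_3$, the last inequality gives $N(R)\le2C_1$, and then $N(2R)\le C_3$ by \eqref{eq:double}. As $N(R)\le C_3$ for small $R$, induction gives $N(R)\le2C_1$ for all $R$. Letting the cubes exhaust $\R^n$, we get $\Lambda\le2C_1$ from \eqref{eq:extr}. In either case, $\Lambda\le\max\{2C_1,4C_2(C_3+1)\}$.
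\end{proof}

\begin{lemma}\label{lem:raise}
If \eqref{eq:T} holds and $\ell<j\le\min\{k,n\}$, then $(\TT_j)$ holds.
\end{lemma}
\begin{proof}
Let $I:=|\cdot|^{j-\ell-n}$. For test maps, $|D^{k-j}u|\lesssim I\star|D^{k-\ell}u|$. Moreover,
\[
\int_{B_r(z)}I(y-x)\dd y\lesssim r^{j-\ell}\min\{1,(r/|x-z|)^{n-j+\ell}\}.
\]
By \eqref{eq:annuli}, $\|I\star\mu\|_{n-\ell}\lesssim\|\mu\|_{n-j}$. Apply \eqref{eq:T} to the measure $I\star\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
If $\ell=n-d$ is odd, apply Proposition~\ref{prop:main} to $F=\A u$ and use \eqref{eq:rep}. A general $\mu$ is reached by truncation and mollification, which do not increase $\|\mu\|_d$.

Now let $\ell>n-d$, and let $\ell_0\le\ell$ be the least odd integer with $\ell_0\ge n-d$. If $\ell_0<n$, then $\A$ is $(n-\ell_0)$--vanishing. So $(\TT_{\ell_0})$ holds and Lemma~\ref{lem:raise} applies. If $\ell_0=n$, then $\ell=n$ is odd and \cite[Thm.~1.3]{R} applies. The last assertion follows from Lemma~\ref{lem:Cell}.
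\end{proof}

\section{Consequences of Theorem~\ref{thm:trace} and examples}\label{sec:cons}
\subsection{Estimates in $\BV^\A$}
The passage to the maximal function below is a dual form of a theorem of \textsc{Adams} \cite{Ad}.

\begin{lemma}\label{lem:max}
Let $\A$ be elliptic and satisfy \eqref{eq:T}. Let $v\in\BVA$ have compact support, and let $\ell\le j\le\min\{k,n\}$. Then
\[
\int M(D^{k-\ell}v)\dd\mu\lesssim\|\mu\|_{n-\ell}\|\A v\|,\qquad\|D^{k-j}v\|_{\Lb^{n/(n-j),1}}\lesssim\|\A v\|.
\]
\end{lemma}
\begin{proof}
By mollification and Fatou's Lemma, we may assume that $v$ is smooth. Let $f:=|D^{k-\ell}v|$, and choose a Borel function $r>0$ with $Mf(x)\le2\fint_{B_{r(x)}(x)}f$. Then $\int Mf\dd\mu\le2\int f\dd\mu'$, where
\[
\mu'(Z):=\int\frac{\mathscr L^n(Z\cap B_{r(x)}(x))}{\mathscr L^n(B_{r(x)}(x))}\dd\mu(x).
\]
For $Z=B_R(z)$ the integrand is at most $C\min\{1,(R/|x-z|)^n\}$. So $\|\mu'\|_{n-\ell}\lesssim\|\mu\|_{n-\ell}$ by \eqref{eq:annuli}, and the first estimate follows.

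The second estimate is $(\TT_n)$ if $j=n$. If $j<n$, it follows from $(\TT_j)$ and Lorentz duality, because $\|g\mathscr L^n\|_{n-j}\lesssim\|g\|_{\Lb^{n/j,\infty}}$ for $g\ge0$.
\end{proof}

\subsection{Examples}
The parity assumption in Theorems~\ref{thm:trace} and~\ref{thm:diff} cannot be dropped.

\begin{example}
Let $k=\ell<n$ be even and $d=n-\ell$. On $\R^\ell_x\times\R^d_y$, consider the elliptic operator $\A u:=(\Delta_x^{\ell/2}u,\,D_yD^{\ell-1}u)$ on scalar functions. For $w\ne0$, the frequencies $\xi\neq0$ with $w\in\im\A[\xi]$ lie either in $\R^\ell\times\{0\}$ or in a single line. So $\A$ is $d$--vanishing. But $u=\log|x|$ lies in $\BVA$, and its averages blow up on a $d$--plane. By Lemma~\ref{lem:max}, \eqref{eq:T} fails.
\end{example}

In that example a restriction of $\A$ fails to be weakly canceling. Excluding this is still not enough.

\begin{example}\label{ex:nonuniform}
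Let $\partial,\bar\partial$ be the Wirtinger derivatives in $x_1+\mathrm ix_2$. For $u\colon\R^3\to\C^2$, put
\[
\A u:=\big(\bar\partial^2u_1+\partial_1\partial_3u_2,\ \partial^2u_2,\ \partial_3^2u_1,\ \partial_3^2u_2\big).
\]
Then $\A$ is elliptic and canceling, and $\A_H$ is weakly canceling for every $2$--plane $H$. However, $(\TT_2)$ fails.
\end{example}
\begin{proof}
Ellipticity is clear. If $\xi_3=0\ne\xi_3'$, the last two components show that $\im\A[\xi]\cap\im\A[\xi']=\{0\}$. So $\A$ is canceling, and so is $\A_H$ for every $2$--plane $H\ne\{\xi_3=0\}$. On the remaining plane the operator reduces to $(\bar\partial^2u_1,\partial^2u_2)$. This is weakly canceling, since $(\xi_1\pm\mathrm i\xi_2)^{-2}$ has mean zero on the circle.

For $0<\eps<1/2$, let $z:=x_1+\eps x_3+\mathrm ix_2$ and
\[
u:=\big(-\eps(4\log|z|+z/\bar z),\ z/\bar z\big).
\]
On functions of $z$ we have $\partial_3=\eps\partial_1$. For $z\neq0$,
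\[
\partial^2(z/\bar z)=0,\qquad\partial_1^2(z/\bar z)=-2\bar z^{-2}+2z\bar z^{-3}=\bar\partial^2(4\log|z|+z/\bar z).
\]
So the first two components of $\A u$ vanish, and the last two are $O(\eps^2|z|^{-2})$.

Let $\delta:=\exp(-\eps^{-2})$. Using cut--offs, modify $u$ outside $\{2\delta\le|z|\le1\}$ so that it vanishes for $|z|\ge2$ and equals $(4/\eps,0)$ for $|z|\le\delta$. On the two transition annuli the second derivatives are $O(|z|^{-2})$. The resulting smooth function of $z$ satisfies
\[
\int_{\C}|\A u|\lesssim1+\eps^2\log(1/\delta)=2.
\]
Multiply it by $\varphi(x_3/R)$, where $0\neq\varphi\in\mathrm C_c^\infty(\R)$, and let $\mu$ be the length measure on $\{z=0\}$. As $R\to\infty$, $(\TT_2)$ would give $1/\eps\lesssim1$, which is false for small $\eps$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:diff} and~\ref{thm:nec}}\label{sec:diff}
We use standard facts on densities \cite[Thm.~2.56]{AFP}. The upper $(n-\ell)$--density of $|\A u|$ is finite $\Haus^{n-\ell}$--a.e. The set $\Theta_\ell$ is $\sigma$--finite for $\Haus^{n-\ell}$, and its $|\A u|$--null subsets are $\Haus^{n-\ell}$--null. Sets of finite $\Haus^{n-\ell}$--measure disjoint from $\Theta_\ell$ are $|\A u|$--null. We also use Frostman's Lemma \cite[Ch.~8]{Mat}: a Borel set of positive $\Haus^a$--measure contains a compact set of finite $\Haus^a$--measure carrying some $\mu\ne0$ with $\|\mu\|_a\le1$.

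\begin{proposition}\label{prop:point}
Let $\A$ be elliptic and satisfy \eqref{eq:T}. Let $u\in\BVA$, $\ell\le j\le\min\{k,n\}$ and $p=n/(n-j)$. Then $D^{k-j}u\in\TT^{j-\ell,(p,1)}(x)$ for $\Haus^{n-\ell}$--a.e.\ $x$, and $D^{k-j}u\in\ty^{j-\ell,(p,1)}(x)$ for $\Haus^{n-\ell}$--a.e.\ $x\notin\Theta_\ell$.
\end{proposition}
\begin{proof}
We may assume that $u$ has compact support. Put $f:=D^{k-\ell}u$. By Lemma~\ref{lem:max} and Frostman's Lemma, $Mf<\infty$ outside an $\Haus^{n-\ell}$--null set.

We claim that $\Haus^{n-\ell}(S_f\setminus\Theta_\ell)=0$. Otherwise, $S_f\setminus\Theta_\ell$ contains a compact set $Z$ with $|\A u|(Z)=0$ that carries some $\mu\neq0$ with $\|\mu\|_{n-\ell}\le1$. Given $\eps>0$, take an open set $\Omega\supset Z$ with $|\A u|(\Omega)<\eps$. Take $\eta\in\mathrm C_c^\infty(\Omega,[0,1])$ equal to $1$ near $Z$. Since $u\in\mathrm W^{k-1,1}$, the map $v:=\eta(u-\rho_s\star u)$ satisfies $\|\A v\|\le3\eps$ for small $s$. As $u-v$ is smooth near $Z$, we have for $x\in Z$
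\[
\operatorname{osc}(x):=\limsup_{r,r'\downarrow0}\fint_{B_r(x)}\fint_{B_{r'}(x)}|f(y)-f(z)|\dd z\dd y\le2M(D^{k-\ell}v)(x).
\]
Lemma~\ref{lem:max} gives $\int\operatorname{osc}\dd\mu\lesssim\eps$. Hence $\operatorname{osc}=0$ at $\mu$--a.e.\ point. These are Lebesgue points of $f$, a contradiction.

Now consider a point, say $0$, at which $Mf$ and the upper density of $|\A u|$ are finite. If $0\notin S_f$, let $P_0$ be the homogeneous polynomial of degree $k-\ell$ such that $D^{k-\ell}P_0$ is the Lebesgue value of $f$ at $0$. Otherwise let $P_0:=0$. The quantity
\[
e(r):=\sup_{R\le r}\Big(\fint_{B_R}|D^{k-\ell}(u-P_0)|+R^{\ell-n}|\A u|(B_R)\Big)
\]
is bounded as $r\downarrow0$. It tends to zero if $0\notin S_f\cup\Theta_\ell$.

By Poincar\'e's inequality, there are polynomials $P_r$ of degree less than $k-\ell$ (zero if $k=\ell$) with $\fint_{B_r}|u-P_0-P_r|\lesssim r^{k-\ell}e(r)$. The coefficients of degree $i$ of $P_r-P_{r'}$, $r/2\le r'\le r$, are bounded by $Cr^{k-\ell-i}e(r)$. Summing geometric series, we see that $P_0+P_r$ converges to a polynomial $P$ of degree at most $k-\ell$ with
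\[
\fint_{B_r}|u-P|\lesssim r^{k-\ell}e(r).
\]
Note that $\A P=0$. Apply Lemma~\ref{lem:max} to the product of $u-P$ with a cut--off function between $B_r$ and $B_{2r}$. By \eqref{eq:interior},
\[
\|D^{k-j}(u-P)\|_{\Lb^{p,1}(B_r)}\lesssim|\A u|(B_{3r})+r^{-k}\|u-P\|_{\Lb^1(B_{3r})}\lesssim r^{n-\ell}e(3r).
\]
Since $n-\ell=(j-\ell)+n/p$, both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
By Theorem~\ref{thm:trace} and Proposition~\ref{prop:point}, it remains to describe $\Theta_\ell$. We have $\cA\A u=0$, and $\A$ is $d$--vanishing. By \cite[Thm.~1.3]{ADHR}, $|\A u|$ therefore vanishes on sets of zero $d$--dimensional integral geometric measure.

If $\ell>n-d$, then $\Haus^d(\Theta_\ell)=0$. So $\Theta_\ell$ is $|\A u|$--null, and hence $\Haus^{n-\ell}$--null. If $\ell=n-d$, the same reasoning applies to the purely unrectifiable part of $\Theta_\ell$, by the Besicovitch--Federer projection theorem \cite[Ch.~18]{Mat}.
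\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nec}]
Moving $j-\ell$ derivatives onto the mollifier, we see that the hypothesis implies
\begin{equation}\label{eq:avg}
\limsup_{r\downarrow0}|\rho_r\star D^{k-\ell}u(x)|<\infty\qquad\text{for $\Haus^{n-\ell}$--a.e. }x.
\end{equation}
Suppose that $\A[\xi]v=0$ with $\xi,v\neq0$. Take $u=g(x\cdot\xi)v$, where $g^{(k-\ell)}(t)=|t|^{-1/2}$. Then $\A u=0$, and \eqref{eq:avg} fails on $\xi^\perp$. So $\A$ is elliptic.

For the other claims we take $u=U\circ\pi_H$, so that $\A u=\A_HU\otimes(\Haus^{n-\dim H}\res H^\perp)$. Suppose first that $\dim H=\ell$ and $\A_H$ is not weakly canceling. By \cite[\S3]{R}, there is $U$ such that $\A_HU$ is a point mass and $D^{k-\ell}U-c\log|\cdot|$ is bounded for some tensor $c\ne0$. Then \eqref{eq:avg} fails on $H^\perp$.

Suppose next that $\dim H=\ell+1$ and $\A_H$ is not canceling. By \cite[Lem.~2.5]{R}, there is $U_0$ with $\A_HU_0=w\delta_0\ne0$ such that $D^{k-\ell}U_0$ is $(-1)$--homogeneous and smooth away from $0$. Up to sign, one of its components $\kappa$ satisfies $\kappa(-z)\ge c/|z|$ on an open convex cone $\mathcal C\subset H$. Choose linearly independent $a,b\in\mathcal C$. Let $\gamma$ be the natural probability measure on the four--corner Cantor set
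\[
Z:=\Big\{\sum_{i\ge1}4^{-i}\omega_i\colon\omega_i\in\{0,a,b,a+b\}\Big\}\subset\mathcal C\cup\{0\},
\]
and put $U:=U_0\star\gamma$. Then $\A_HU=w\gamma$ and $\|\gamma\|_1<\infty$.

For $x\in Z$, let $Z_i(x)$ consist of the points of $Z$ that share their first $i$ digits with $x$. By the homogeneity and smoothness of $\kappa$, the component of $\rho_{4^{-i}}\star D^{k-\ell}u$ corresponding to $\kappa$ differs on $x+H^\perp$ from
\[
s_i(x):=\int_{Z\setminus Z_i(x)}\kappa(x-y)\dd\gamma(y)
\]
by an amount bounded independently of $i$. Suppose that the digits $\omega_{i+1},\dots,\omega_{i+N_0}$ of $x$ vanish, where $N_0$ is a large fixed integer. For $y\in Z_i(x)\setminus Z_{i+1}(x)$, the vector $4^i(y-x)$ then lies in a fixed compact subset of $\mathcal C$. So $s_{i+1}(x)-s_i(x)\ge c'>0$.

The digits of $\gamma$--a.e.\ $x$ contain arbitrarily long runs of zeros. For such $x$, the sequence $s_i(x)$ is unbounded. Hence \eqref{eq:avg} fails almost everywhere for $\gamma\otimes(\Haus^{n-\ell-1}\res H^\perp)$. This measure has growth of order $n-\ell$, so \eqref{eq:avg} fails on a set of positive $\Haus^{n-\ell}$--measure.
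\end{proof}

Corollary~\ref{cor:curves} now follows. Theorem~\ref{thm:trace} with $d=1$ gives (a)$\Rightarrow$(b), Proposition~\ref{prop:point} gives (b)$\Rightarrow$(c), and Theorem~\ref{thm:nec} gives (c)$\Rightarrow$(a).

\section{Proof of Theorem~\ref{thm:first}}\label{sec:first}
Let $\A$ be $\C$--elliptic of order one. Theorem~\ref{thm:trace} gives (b). By Lemma~\ref{lem:Cell} and Theorem~\ref{thm:diff}(b) with $\ell=j=1$, we have $\Haus^{n-1}(S_u\setminus\Theta_1)=0$, and $\Theta_1$ is countably $\Haus^{n-1}$--rectifiable. On the other hand, $S_u\setminus J_u$ meets every Lipschitz hypersurface in an $\Haus^{n-1}$--null set \cite[\S2.3]{AS}. This proves (c), and (c) clearly implies (d).

For the converses we use \cite[Thm.~1.4]{GRVS}. It states that, for first order operators, each of the following is equivalent to $\C$--ellipticity:
\begin{enumerate}[label={\rm(\roman*)}]
\item the inequality in (b) holds for the surface measure of every hyperplane;
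\item $\A$ is elliptic and $\A_H$ is canceling for every $2$--plane $H$.
\end{enumerate}
Now (b) implies (i), and (d) implies (ii) by Theorem~\ref{thm:nec} with $\ell=j=1$.\qed

\end{document}
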